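\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{Claim}{Claim}
\newtheorem*{mlemma}{Main Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mc}{\mathcal}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\cont}{\mathfrak c}
\newcommand{\bv}[1]{[\![#1]\!]}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Col}{Col}

\begin{document}

\title{Cardinals Without Saturated Almost Disjoint Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An almost disjoint family $\mc A\subseteq[\theta]^\omega$ is called
\emph{saturated} iff each countably infinite subset of $\theta$ either contains
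a member of $\mc A$ or is almost covered by finitely many members. Saturated
families exist on all infinite cardinals in $L$, and also after adding
$\omega_1$ dominating reals to any model.

We show, relative to large cardinals, that their existence is not provable in
ZFC. In our model the continuum is large, and every MAD family of countable
subsets of a sufficiently large set has a trace of size $\omega_1$ on some
countable set. Consequently only boundedly many cardinals carry saturated
families.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the question whether every infinite set carries a saturated
almost disjoint family.

\begin{definition}[\cite{HJSo,GJS}]
An infinite almost disjoint family $\mc A\subseteq[\theta]^\omega$ is
\emph{saturated} iff every $X\in[\theta]^\omega$ which is not covered, modulo a
finite set, by finitely many members of $\mc A$ contains a member of $\mc A$.
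\end{definition}

For $\theta=\omega$ these are the completely separable MAD families of Hechler
\cite{He} and of Erd\H os and Shelah \cite{ES}. They exist if
$\cont<\aleph_\omega$, and if $\mathfrak s\le\mathfrak a$ (\cite{Sh11,MRS}).
Baumgartner obtained saturated families on every $\aleph_n$ from CH (see
\cite{SoSo}). Hajnal, Juh\'asz and Soukup \cite{HJSo} proved that they exist on
all infinite cardinals after $\omega_1$ dominating reals are added iteratively
to an arbitrary model. Goldstern, Judah and Shelah \cite{GJS} reached the same
conclusion from assumptions that hold in $L$. Recently Soukup and
Szentmikl\'ossy \cite{SoSz} showed that, under GCH, a saturated family on
$\aleph_\omega$ can be obtained from the weak Freese--Nation property of
$[\aleph_\omega]^\omega$. As they point out, Chang's Conjecture at
$\aleph_\omega$, which refutes several related principles, is compatible with
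the existence of such a family.

All these results are positive, and they leave open whether any assumption
beyond ZFC is needed. We prove that one is. Let us say that $X$ \emph{hits} $A$
iff $X\cap A$ is infinite, and write
$\mc A\restriction X=\{A\cap X: A\in\mc A,\ X\text{ hits }A\}$.

\begin{theorem}\label{tm:main}
Assume GCH, and assume that there is a supercompact cardinal with
$\omega+\omega$ measurable cardinals above it. Then in some generic extension
$\cont>\omega_1$, and there is a cardinal $\Theta$ with the following property:
for each $\theta\ge\Theta$ and each MAD family $\mc A\subseteq[\theta]^\omega$
there is a countable set $X$ with $|\mc A\restriction X|=\omega_1$.

In particular, no cardinal $\theta\ge\Theta$ carries a saturated family.
\end{theorem}

To see the last sentence, note that a saturated family $\mc A$ is MAD. Suppose
that $X$ hits distinct $A_n\in\mc A$ for $n<\omega$. Pick infinite sets
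$X_n\subseteq X\cap A_n\setminus\bigcup_{k<n}A_k$ with $A_n\setminus X_n$
infinite. As $a$ runs through an almost disjoint family of size $\cont$ on
$\omega$, the sets $\bigcup_{n\in a}X_n$ contain pairwise distinct members of
$\mc A$. Hence $|\mc A\restriction X|=\cont$.

In Section \ref{sc:ground} we reduce Theorem \ref{tm:main} to a statement about
MAD families on $\omega$. The remaining sections prove that statement. We choose
a finite support iteration generically, and we protect the maximality of small
traces by endomorphisms of the Boolean algebras of the iteration.

The construction borrows from several sources. Its $\omega_1$ levels are
modelled on the rows of the matrix iterations of Blass and Shelah \cite{BS} and
of Brendle and Fischer \cite{BF}. Ultrapowers of c.c.c.\ forcings come from
Shelah \cite{Sh04}. The ladders of Section \ref{sc:ground} are relatives of the
strongly almost disjoint families of Hajnal, Juh\'asz and Shelah \cite{HJSh}.
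The three steps of that section adapt ideas of Shelah \cite{Sh79}, of Foreman
and Magidor \cite{FM}, and of Jakob, Levine and Poveda \cite{JL,JP},
respectively.

Our cardinal $\Theta$ is larger than $\cont$. We do not settle the cases
$\theta=\omega$ and $\theta=\aleph_\omega$; see Problem \ref{pr:last}.

\section{The ground model}\label{sc:ground}

\begin{definition}
Let $\mu$ be a strong limit cardinal of countable cofinality with
$2^\mu=\mu^+=\lambda$. A set is \emph{small} iff its size is less than $\mu$. A
\emph{filtration} of $\lambda$ is a continuous increasing sequence
$\langle\D_\gamma:\gamma<\lambda\rangle$ of ideals with union $[\lambda]^{<\mu}$
such that $\D_0=\{\emptyset\}$ and each $\D_{\gamma+1}$ is countably generated.
For $s\subseteq\lambda$ put
\[
\st(s)=\{\gamma:\text{some subset of $s$ belongs to }
\D_{\gamma+1}\setminus\D_\gamma\}.
\]
\end{definition}

\begin{theorem}\label{tm:omega}
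Let $\mu$, $\lambda$ and $\langle\D_\gamma:\gamma<\lambda\rangle$ be as above,
and assume the following.
\begin{enumerate}[({H}1)]
\item There is a measurable cardinal $\kappa<\mu$.
\item The set $\st(s)$ is countable for each countable $s\subseteq\lambda$.
\item Stationarily many $\delta<\lambda$ have a \emph{ladder}, that is, a
cofinal subset of type $\omega_1$ which hits no member of $\D_\delta$.
\item $\{T_\xi:\xi<\omega_1\}\subseteq[\omega]^\omega$ is almost disjoint,
$U^\circ$ is a free ultrafilter on $\omega$, and each member of $U^\circ$ hits
all but countably many $T_\xi$.
\end{enumerate}
Then some forcing of size at most $2^\lambda$ preserves the cardinals up to
$\lambda$ and forces $\cont=\lambda$, together with the following statement: if
$\mc A$ is a MAD family on $\omega$, each of whose members hits only countably
many $T_\xi$, then $|\mc A\restriction X|=\omega_1$ for some
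$X\subseteq\omega$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{tm:main} from Theorem \ref{tm:omega}]
Let $\kappa_0$ be supercompact. Let $\mu$ be the supremum of the first $\omega$
measurable cardinals above $\kappa_0$, and let $\lambda=\mu^+$. Let $\Theta_n$,
$n<\omega$, be the next measurable cardinals, with supremum $\Theta$.

A \emph{reflection} is an elementary embedding $\pi:V_{\bar\chi}\to V_\chi$,
with $\chi$ large and $\bar\chi<\kappa_0$, which sends its critical point to
$\kappa_0$. By Magidor \cite{Ma}, every set is in the range of a reflection.

\medskip\noindent\textbf{Step 1.} \emph{We arrange \textup{(H4)}.}

Fix a normal measure on each $\Theta_n$. Since $2^\Theta=\Theta^+$, there is a
$<^*$-increasing sequence $\langle f_\alpha:\alpha<\Theta^+\rangle$ in
$\prod_n(\Theta_n\setminus\bigcup_{k<n}\Theta_k)$ such that, given measure one
sets $H_n$, every large enough $\alpha$ satisfies $f_\alpha(n)\in H_n$ for
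almost all $n$. The ranges $S_\alpha$ of these functions are almost disjoint. If
$E\subseteq\Theta^+$ is unbounded, then $\bigcup_{\alpha\in E}S_\alpha$ has
measure one in $\Theta_n$ for almost all $n$.

The sequence $\langle S_\alpha:\alpha<\Theta^+\rangle$ has at most $\kappa_0$
preimages under reflections. So one of them, say
$\langle T_\xi:\xi<\bar\Theta^+\rangle$, satisfies:
\begin{equation}\label{eq:refl}
\begin{gathered}
\text{for each club $C\subseteq\Theta^+$ there is a reflection $\pi$ such that}\\
\sup\pi[\bar\Theta^+]\in C\text{ and }\pi[T_\xi]=S_{\pi(\xi)}\text{ for all }\xi.
\end{gathered}
\end{equation}
Let $V_1$ be the extension by $\Col(\omega,\bar\Theta)$, and identify
$\bar\Theta$ with $\omega$. In $V_1$ we have GCH and $\bar\Theta^+=\omega_1$,
and every uncountable subset of $\omega_1$ contains an unbounded set from $V$.
Hence
\begin{equation}\label{eq:luzin}
\bigcap_{k<l}\ \bigcup_{\xi\in E_k}T_\xi\text{ is infinite whenever
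$E_0,\dots,E_{l-1}\subseteq\omega_1$ are uncountable.}
\end{equation}
This is equivalent to the existence of $U^\circ$ as in (H4), because a free
ultrafilter is as required iff it contains all these unions. Note that (H4) is
preserved by forcings that add no reals.

\medskip\noindent\textbf{Step 2.} \emph{We prepare for \textup{(H2)}.}

Work in $V_1$. For each inaccessible limit of measurables $\nu\le\kappa_0$, let
$\mu(\nu)$ be the supremum of the next $\omega$ measurables, and fix a
filtration of $\mu(\nu)^+$. In extensions we use the ideals that it generates.
Call $\gamma$ \emph{reachable} iff there are sets $m_n$, $n<\omega$, such that
each member of $\D_\gamma$ is contained in some $m_n$, and each $m_n$ is the
union of an increasing $\omega_1$-sequence from $\D_\gamma$. Let
$\mathbb A_\nu$ consist of the closed bounded subsets of $\mu(\nu)^+$ whose
limit points of cofinality $\omega_1$ are reachable, ordered by end-extension.

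This poset is strategically closed for every length $\vartheta<\mu(\nu)$.
Indeed, fix cardinals $\vartheta_n\ge\vartheta$ converging to $\mu(\nu)$. At her
$i$-th move the second player chooses sets $m_{i,n}$ of size at most
$\vartheta_n$, increasing in $i$, such that each member of the ideal reached so
far lies in one of them. She then goes up to an ideal that contains them all.
The limits of cofinality $\omega_1$ of such a play are reachable. In particular,
$\mathbb A_\nu$ adds no $\mu(\nu)$-sequences.

Let $V_2$ be the extension by the Easton support iteration of the
$\mathbb A_\nu$ for $\nu\le\kappa_0$. It has no new reals. By the usual
factoring, the measurables between $\nu$ and $\mu(\nu)$ stay measurable, and
$\mu(\nu)^+=2^{\mu(\nu)}$ is preserved.

For every club $C\subseteq\lambda$ in $V_2$ there is a reflection $\pi\in V_1$,
with critical point $\nu$ and with the filtration of $\lambda$ in its range,
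such that $\delta=\sup\pi[\mu(\nu)^+]\in C$. To see this, take a condition
$(p,\dot q)$, where $\dot q$ is its last coordinate, and take $\pi$ with the
iteration, this condition and $\dot C$ in its range. Let $G$ be generic for the
iteration below $\kappa_0$ and contain $(p,\pi^{-1}\dot q)$. Lift $\pi$ to a map
from $V_{\bar\chi}[G\restriction\nu]$ to $V_\chi[G]$. Since $\delta$ has
cofinality $\mu(\nu)^+>\omega_1$, the set $\{\delta\}\cup\bigcup\pi[G(\nu)]$ is
a condition. It extends $q$ and forces $\delta\in\dot C$.

A single $\nu$ works for all $C$. Write $\bar\mu=\mu(\nu)$ and
$\bar\lambda=\bar\mu^+$. Finally, thin out the filtration of $\lambda$, keeping
as indices $0$, the limit points of the generic club, and the ordinals
$\beta+1$ for $\beta$ in that club. Now every index of cofinality $\omega_1$ is
reachable.

\medskip\noindent\textbf{Step 3.} \emph{We arrange \textup{(H3)}.}

Call a subset of $\bar\lambda$ \emph{thin} iff it belongs to $V_2$ and has size
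less than $\bar\mu$ there. Let $\mathbb P$ be the diagonal Prikry forcing that
adds $g\in\prod_n\bar\mu_n$, where the $\bar\mu_n$ are measurables converging to
$\bar\mu$. It adds no reals, preserves cofinalities and is $\bar\lambda$-c.c.
Force with $\mathbb P*\Col(\omega_1,\bar\lambda)$, and fix a cofinal
$Z\subseteq\bar\lambda$ of type $\omega_1$.

\begin{Claim}
Given pairwise disjoint finite sets $e_i\subseteq Z$ for $i<\omega_1$, there is
a countable $I\subseteq\omega_1$ such that each thin set is disjoint from $e_i$
for some $i\in I$.
\end{Claim}

\begin{proof}[Proof of the Claim]
Start with any condition $(p,\dot q_0)$. We choose pairwise disjoint bounded
intervals $J_s\subseteq\bar\lambda$, one for each stem $s$, and
$\mathbb P$-names $\dot q_{n+1}\le\dot q_n$ and $\dot\imath_n$, such that $p$
forces
\[
\dot q_{n+1}\Vdash e_{\dot\imath_n}\subseteq J_{g\restriction(n+1)}.
\]
Treat the stems of length $n+1$ one at a time. For $s$, take $\mathbb P$-names
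for an extension of $\dot q_n$, for an index $i$, and for the value which that
extension gives to $e_i$, with this value above all earlier intervals. By the
chain condition there is a bound for the value in $V_2$, and this gives $J_s$.
Then mix these names according to $g\restriction(n+1)$.

Take a lower bound of the $\dot q_n$ and let $I=\{i_n:n<\omega\}$. A set of size
less than $\bar\mu_n$ meets fewer than $\bar\mu_n$ of the intervals. So, by
density, each thin set misses some $J_{g\restriction(n+1)}$.
\end{proof}

Let $\mathbb Q$ consist of the pairs $(e,u)$, where $e\subseteq Z$ is finite and
$u$ is the intersection of $Z$ with a thin set. Put $(e',u')\le(e,u)$ iff
$e\subseteq e'$, $u\subseteq u'$ and $(e'\setminus e)\cap u=\emptyset$. This
poset adds a cofinal $B\subseteq Z$ which hits no thin set.

Any $\omega_1$ conditions have an uncountable subfamily of the form
$p_i=(e\cup e_i,u_i)$, where $e_{i'}$ lies above $e\cup e_i\cup u_i$ for $i<i'$.
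For any uncountable index sets $I_0,\dots,I_{l-1}$ there are then distinct
$i_k\in I_k$ such that the $p_{i_k}$ have a common extension. Indeed, take
countable $I'_k\subseteq I_k$ as in the Claim, with $I'_0<\dots<I'_{l-1}$, and
choose the $i_k\in I'_k$ from the top down. In particular, $\mathbb Q$ is c.c.c.

It also preserves \eqref{eq:luzin}. Suppose that $p$ forces the sets $\dot E_k$
to be uncountable. Choose $p_i\le p$ of the above form and $\xi_{i,k}>i$ with
$p_i\Vdash\xi_{i,k}\in\dot E_k$. For each $k$, the set of those $n$ for which
$I_k(n)=\{i:n\in T_{\xi_{i,k}}\}$ is uncountable contains uncountably many
$T_\xi$. So there are arbitrarily large $n$ for which all the $I_k(n)$ are
uncountable. The previous paragraph gives an extension of $p$ forcing
$n\in\bigcap_k\bigcup_{\xi\in\dot E_k}T_\xi$.

Let $V_3$ be the resulting model. It satisfies (H1) and (H4). Every club of
$\lambda$ contains one from $V_2$. If $\pi$ and $\delta$ are as in Step 2, then
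each member of $\D_\delta$ is contained in $\pi(m)$ for a thin set $m$. So
$\pi[B]$ is a ladder, and (H3) holds.

Countable sets of ordinals in $V_3$ are covered by countable sets of
$V_2^{\mathbb P}$, so it suffices to check (H2) in the latter model. If $\st(s)$
were uncountable, then the supremum $\gamma$ of its first $\omega_1$ elements
would be reachable. Each $s\cap m_n$ belongs to some $\D_{\gamma_n}$ with
$\gamma_n<\gamma$. Hence $\st(s)\cap\gamma$ is bounded by $\sup_n\gamma_n$, a
contradiction.

\medskip
Now apply Theorem \ref{tm:omega} over $V_3$. The whole forcing has size less
than $\Theta$. Let $\mc A\subseteq[\theta]^\omega$ be MAD, where
$\theta\ge\Theta$. A countable set hits at most $\cont$ members of any almost
disjoint family. So there is $F:\Theta^+\to\Theta^+$ such that
$\beta<F(\alpha)$ whenever a member of $\mc A$ hits both $S_\alpha$ and
$S_\beta$. Apply \eqref{eq:refl} to a club from $V$ consisting of closure points
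of $F$. Pulling $\mc A\restriction\pi[\bar\Theta]$ back along $\pi$, we get a
MAD family on $\bar\Theta$ whose members each hit only countably many $T_\xi$.
This family has a trace of size $\omega_1$, and hence so does $\mc A$.
\end{proof}

For the rest of the paper we assume the hypotheses of Theorem \ref{tm:omega}.

\section{Iterations}

Homomorphisms of Boolean algebras are only required to preserve finite
operations. We use freely Sikorski's theorem: a homomorphism from a subalgebra
into a complete algebra extends to the whole algebra.

A \emph{name} over a complete algebra $\B$ is a sequence $x\in\B^\omega$. Its
value in $V[G]$ is $\{k:x(k)\in G\}$, which we also denote by $x$. Elements of
$\B$ are identified with constant names. Homomorphisms act on names
coordinatewise, and they fix the canonical names of ground model sets. The
following observation is used throughout.
\begin{equation}\label{eq:transfer}
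\begin{gathered}
\text{If $b$ forces that a Boolean combination of $x_1,\dots,x_n$ is contained in $k$,}\\
\text{then $hb$ forces the same about $hx_1,\dots,hx_n$.}
\end{gathered}
\end{equation}

\begin{definition}
An \emph{iteration} of length $\gamma$ consists of the following objects.
\begin{enumerate}[(a)]
\item Complete Boolean algebras $\B_\beta$ for $\beta\le\gamma$, each a complete
subalgebra of the later ones. Here $\B_0=\{0,1\}$, and at a limit stage the
union of the earlier algebras is dense. We write $\B=\B_\gamma$.
\item For $\beta<\gamma$, retractions $\varrho_{\beta,n}:\B_{\beta+1}\to\B_\beta$
for $n<\omega$, and a $\B$-name $\mc V_\beta$ of a free ultrafilter on $\omega$,
such that for all $b\in\B_{\beta+1}$ it is forced that
\[
b\in G\iff\{n:\varrho_{\beta,n}b\in G\}\in\mc V_\beta.
\]
\item For limit $\beta\le\gamma$ of countable cofinality, retractions
$\varrho^*_{\beta,n}:\B_\beta\to\B_{\beta_n}$, where $\beta_n\nearrow\beta$.
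\item One more $\B$-name $\mc V_*$ of a free ultrafilter.
\end{enumerate}
In an \emph{end-extension} the algebras and retractions are kept, and the
ultrafilters are extended.
\end{definition}

Data as in (b) exist iff the quotient $\B_{\beta+1}/G$ is forced to be
$\sigma$-centered, since retractions correspond to names of ultrafilters on the
quotient. Thus we are dealing with finite support iterations of
$\sigma$-centered posets, and all our algebras are c.c.c. Recall that such an
iteration is itself $\sigma$-centered if its length is less than $\cont^+$.

We define a countable \emph{support} $\supp(b)\subseteq\gamma$ by induction on
the first stage at which $b$ appears. At stage $0$ it is empty. At stage
$\beta+1$ it is $\{\beta\}\cup\bigcup_n\supp(\varrho_{\beta,n}b)$, and at a
limit $\beta$ it is $\bigcup_n\supp(\varrho^*_{\beta,n}b)$. The support of a
name is the union of the supports of its entries.

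For countable $u\subseteq\gamma$, let $\B[u]$ be the closure of $\{0,1\}$ under
the operations
\[
\langle b_n:n<\omega\rangle\mapsto\bv{\{n:b_n\in G\}\in\mc V_\beta},
\qquad\beta\in u\cup\{*\}.
\]
This is a subalgebra of size at most $\cont$. It does not change in
end-extensions, and $b\in\B[\supp b]$.

An \emph{assignment} is a system $\mc W$ of ultrafilters $\mc W_\beta$ on
$\omega$, for $\beta\in\gamma\cup\{*\}$, with $\mc W_*$ free. It determines an
ultrafilter $G(\mc W)$ on $\B$ by induction. For $b\in\B_{\beta+1}$ put
$b\in G(\mc W)$ iff $\{n:\varrho_{\beta,n}b\in G(\mc W)\}\in\mc W_\beta$. At
limits use $\varrho^*_{\beta,n}$ and $\mc W_*$ in the same way. A $\B$-name of
an assignment gives the endomorphism $b\mapsto\bv{b\in G(\mc W)}$. Its value at
$b$ depends only on the $\mc W_\beta$ with $\beta\in\supp(b)\cup\{*\}$, and the
assignment $\mc V$ gives the identity.

For a set $Z$ of ordinals, let $\tr_Z$ be the endomorphism obtained by replacing
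$\mc V_\beta$ with $\mc V_*$ for $\beta\in Z$. Then $\tr_Zb$ belongs to
$\B[\supp(b)\setminus Z]$. It depends only on $Z\cap\supp(b)$, and it equals $b$
if this intersection is empty.

A \emph{stem} is a finite partial function $\sigma:\gamma\to\omega$. The
elements \emph{secured} by $\sigma$ form the least upward closed set which
contains $1$, and which contains $b\in\B_{\beta+1}$ whenever $\sigma(\beta)$ is
defined and the set contains $\varrho_{\beta,\sigma(\beta)}b$. These elements
belong to $G(\mc W)$ if $\mc W_\beta$ is principal at $\sigma(\beta)$ throughout
the domain of $\sigma$. So elements secured by compatible stems are compatible.
By induction, every nonzero element is secured by some stem.

\subsection*{Free products}

If $\R$ is a complete subalgebra of $\B$, then $\pr_\R b$ denotes the least
element of $\R$ above $b$. Suppose that $\R$ is also a complete subalgebra of
$\C$. The \emph{free product} of $\B$ and $\C$ over $\R$ is generated by the
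meets $a\otimes b$, where $a\in\B$ and $b\in\C$, and $a\otimes b>0$ iff
$\pr_\R a\wedge\pr_\R b>0$. Both factors are complete subalgebras of its
completion, and $\pr_\B(a\otimes b)=a\wedge\pr_\R b$. Forcing with it gives
generic filters $G$ on $\B$ and $H$ on $\C$.

\begin{lemma}\label{lm:union}
If $U_1\in V[G]$ and $U_2\in V[H]$ are free ultrafilters that agree on
$V[G\cap\R]$, then each $x\in U_1$ hits each $y\in U_2$.
\end{lemma}

\begin{proof}
Suppose that $a\in G$, $b\in H$ and $a\otimes b\Vdash x\cap y\subseteq k$. Put
$x'(l)=\pr_\R(a\wedge x(l))$ and $y'(l)=\pr_\R(b\wedge y(l))$. Then
$x\subseteq x'$, $y\subseteq y'$ and $x'\cap y'\subseteq k$. This is impossible,
because $x',y'\in V[G\cap\R]$.
\end{proof}

Below, $H(\chi)$ carries a fixed well-ordering. If $m\prec H(\chi)$ is countably
closed and contains the iteration, then $\B\cap m$ is a complete subalgebra of
$\B$. Moreover, an ultrafilter name that belongs to $m$ restricts to a
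$(\B\cap m)$-name of an ultrafilter.

\begin{lemma}\label{lm:delta}
Let $r\subseteq m$ be countably closed elementary submodels of $H(\chi)$ that
contain the iteration. Let $\iota_\alpha:m\to H(\chi)$, $\alpha<\kappa$, be
elementary embeddings that fix $r$ pointwise and whose ranges pairwise intersect
in $r$. Suppose that $a\in\B$, $b\in\B\cap m$, and that $a\otimes b>0$ in the
free product over $\B\cap r$. Then $a\wedge\iota_\alpha b>0$ for all but
finitely many $\alpha$.
\end{lemma}

\begin{proof}
Force with the free product below $a\otimes b$. We show by induction on $\beta$
that any $a'\in G\cap\B_\beta$ and $b'\in H\cap\B_\beta$ are secured by stems
$\sigma$ and $\tau\in m$, with domains in $\beta$, whose restrictions to $r$ are
compatible.

At a limit, pass to smaller elements of $G$ and $H$ from an earlier stage.
Consider $\beta+1$. If $\beta\notin m$, then $b'\in\B_\beta$, and we choose
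$\sigma(\beta)$ from the set $\{n:\varrho_{\beta,n}a'\in G\}$. If $\beta\in m$,
we also choose $\tau(\beta)$ from $\{n:\varrho_{\beta,n}b'\in H\}$. If
$\beta\in r$, these two sets intersect by Lemma \ref{lm:union}, applied to the
two interpretations of $\mc V_\beta$, and we take $\sigma(\beta)=\tau(\beta)$.
Then we apply the inductive hypothesis to the retracted elements.

Let $\sigma$ and $\tau$ be the stems obtained for $a$ and $b$. The stem
$\iota_\alpha\tau$ secures $\iota_\alpha b$, and it is compatible with $\sigma$
for all but finitely many $\alpha$.
\end{proof}

\section{Conditions and operators}

A name $x$ is \emph{$\gamma$-visible} iff $\supp(x)\in\D_\gamma$. It is
\emph{new in $[\gamma,\gamma')$} iff some subset of $\supp(x)$ belongs to
$\D_{\gamma'}\setminus\D_\gamma$. A $\gamma$-visible name is never new in
$[\gamma,\gamma')$.

Consider an iteration of length $\gamma<\lambda$ together with a set of arrows
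and a set of promises. An \emph{arrow} is an ordered pair of names. A
\emph{promise} is a triple $(X,A,\mc Y)$, where $X$ and $A$ are names and
$\mc Y$ is a set of names. Each arrow and each promise comes with a
\emph{level}, which is a countable ordinal; the same pair may occur at several
levels. Let $O_\zeta(x)$ be the set of names, including $x$, that can be reached
from $x$ along arrows of level at least $\zeta$. We call $x$
\emph{$\zeta$-fixed} iff $O_\zeta(x)=\{x\}$. \emph{Visible} means
$\gamma$-visible.

In $V[G]$, an \emph{operator} is an ultrafilter $t$ on the set of ground model
endomorphisms of $\B$ such that, for each $b\in G$, we have $hb\in G$ for
$t$-most $h$. Let $\Sigma_\zeta$ consist of the operators $t$ such that, for
each name $x$, we have $hx\in O_\zeta(x)$ for $t$-most $h$. An endomorphism $h$
\emph{honors} $(X,A,\mc Y)$ iff
\[
X\subseteq^* hA\cup\bigcup\mc Y'\quad\text{for some finite }\mc Y'\subseteq\mc Y.
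\]
Let $\Lambda_\zeta$ consist of those $t\in\Sigma_\zeta$ for which each promise
of level $\zeta$ is honored by $t$-most $h$.

\begin{definition}
Such a structure $c$ is a \emph{condition of height $\gamma$} iff the following
hold.
\begin{enumerate}[({C}1)]
\item $\B$ forces $\cont\ge\mu$, and only countably many arrows start at each
name.
\item In a promise $(X,A,\mc Y)$ of level $\zeta$ all names are visible, $X$ and
the members of $\mc Y$ are $\zeta$-fixed, and $A$ is $(\zeta+1)$-fixed.
\item $\B$ forces $\Lambda_\zeta\ne\emptyset$ for each $\zeta<\omega_1$.
\item $\bigcup\D_\gamma=\gamma$, and the visible elements are dense in $\B$. For
countable $u\in\D_\gamma$, all names in $\B[u]^\omega$ are visible. Arrows that
start at visible names end at visible names.
\end{enumerate}
Let $c'$ have height $\gamma'$. We write $c'\le_jc$ iff its iteration
end-extends that of $c$, it keeps all arrows and promises of $c$ of level at
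least $j$, and each of its other arrows of level at least $j$ starts at a name
that is new in $[\gamma,\gamma')$. Let $\mathbb S$ be the set of conditions,
where $c'\le c$ iff $c'\le_jc$ for some $j<\omega_1$.
\end{definition}

By (C1), each $O_\zeta(x)$ is countable, and each name is $\zeta$-fixed for all
large $\zeta$. There are at most $\mu$ visible names, and their values, the
\emph{visible sets}, form a Boolean algebra. If $c'\le c$, then every name of
$c'$ which is not over $\B$ is new in $[\gamma,\gamma')$. By (C1), the algebra
of $c'$ is $\sigma$-centered over $\B$.

Suppose that a structure satisfies (C1)--(C3), except possibly for the
visibility in (C2), and that its algebra has a dense set of size $\mu$. Then we
can turn it into a condition by \emph{raising the height}. We take
$M\prec H(\chi)$ of size $\mu$, with $\mu\subseteq M$, which contains the
structure and the filtration. We then add trivial steps, with
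$\mc V_\beta=\mc V_*$, up to $M\cap\lambda$. The visible names become exactly
the names in $M$, because $\D_{M\cap\lambda}=M\cap[\lambda]^{<\mu}$. Any further
parameter can be put into $M$.

\subsection*{Operators}

Define the product of two operators by
\[
S\in st\iff\text{for $t$-most $h$, for $s$-most $g$, we have }g\circ h\in S.
\]
The operators form a compact semigroup in which each map $t\mapsto st$ is
continuous. For a filter $\mc F$ put
\[
\mc Ft=\{x: x\text{ is visible and }hx\in\mc F\text{ for $t$-most }h\}.
\]
By \eqref{eq:transfer} this does not depend on the choice of names. For
$t\in\Sigma_0$ we have $(\mc Fs)t=\mc F(st)$. If $U$ is a free ultrafilter on an
algebra of sets which, for each visible $x$, contains $hx$ for $t$-most $h$,
then $Ut$ is a free ultrafilter on the visible sets. A filter $\mc F$ of visible
sets is \emph{$\zeta$-stable} iff $\mc F\subseteq\mc Ft$ for some
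$t\in\Lambda_\zeta$.

\begin{lemma}\label{lm:dyn}
The sets $\Sigma_\zeta$ form a decreasing sequence of closed semigroups. Each
$\Lambda_\zeta$ is closed and contains $\Sigma_\zeta\Lambda_\zeta$ and
$\Lambda_\zeta\Sigma_{\zeta+1}$. For every $j<\omega_1$ there is
$e\in\Sigma_j$ such that $e\in e\Lambda_\zeta$ for all $\zeta\ge j$.
\end{lemma}

\begin{proof}
The first two sentences follow from (C2) and \eqref{eq:transfer}. For the last
one we choose decreasing sets $I_\zeta\subseteq\Sigma_j$ for $\zeta\ge j$, where
$I_\zeta$ is minimal among the nonempty closed sets $I$ with
$I\Sigma_\zeta\subseteq I$.

By minimality, $p\Sigma_\zeta=I_\zeta$ for all $p\in I_\zeta$. Since
$\Sigma_\zeta\Lambda_\zeta\subseteq\Lambda_\zeta$, the nonempty closed set
$J_\zeta=p\Lambda_\zeta\subseteq I_\zeta$ does not depend on $p\in I_\zeta$.
Also $J_\zeta\Sigma_{\zeta+1}\subseteq J_\zeta$, so we may choose
$I_{\zeta+1}\subseteq J_\zeta$. At limits we work inside the intersection. Any
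$e\in\bigcap_\zeta I_\zeta$ belongs to each $J_\zeta=e\Lambda_\zeta$.
\end{proof}

\subsection*{Extending conditions}

Let $\B'$ be $\sigma$-centered over the algebra $\B$ of a condition, as
witnessed by retractions $\varrho_n$ and an ultrafilter $\mc V$. Each
endomorphism $h$ of $\B$ has a \emph{canonical extension} to $\B'$, given by
\[
\tilde hb=\bv{\{n:h\varrho_nb\in G\}\in\mc V}.
\]
For a name $x$ over $\B'$, let $\hat x$ be a name over $\B$ that enumerates all
the $\varrho_nx(k)$. Then $\tilde hx$ depends only on $h\hat x$, and it equals
$x$ if $h\hat x=\hat x$. If $x$ is not over $\B$, its \emph{canonical arrows} of
level $\zeta$ lead to those $\tilde hx\ne x$ for which
$h\hat x\in O_\zeta(\hat x)$. Altogether $x$ has countably many canonical
arrows.

\begin{lemma}\label{lm:mathias}
Let $c$ be a condition. Let $\mc F$ be a name of a free filter of visible sets
which is forced to be $\zeta$-stable for all $\zeta\ge j$. Then there is
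$c'\le_jc$ which adds a Mathias generic pseudo-intersection $z$ of $\mc F$. The
name $z$ is visible and $0$-fixed, and no arrows are added at old names.

Moreover, if $\zeta\ge j$, $t\in\Lambda_\zeta$ and $\mc F\subseteq\mc Ft$, then
some operator in $\Lambda_\zeta(c')$ contains $\{\tilde h:h\in S\}$ for every
$S\in t$.
\end{lemma}

\begin{proof}
Mathias conditions are pairs $(s,x)$ with $s$ finite and $x\in\mc F$. For each
$s$ choose a retraction $\varrho_s$ that sends all conditions with stem $s$ to
$1$. Let $\mc V$ be a free ultrafilter concentrating on the initial segments of
$z$. Add the canonical arrows, drop the promises of level below $j$, and raise
the height. Since $\varrho_sz=s$, the name $z$ gets no arrows.

It remains to prove the last assertion, which also gives (C3). Work in $V[G]$.
Given $S\in t$, $b\in G$, and a visible $x$ with $b\Vdash x\in\mc F$, choose
$h\in S$ with $hb\in G$ and $hx\in\mc F$. If $s'$ end-extends $s$, then
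\[
h\varrho_{s'}(b\wedge(s,x))\ge hb\wedge\bv{s'\setminus s\subseteq hx}.
\]
So $(s,x\cap hx)$ forces $\tilde h(b\wedge(s,x))$ into the generic filter. By
density and compactness the required operator exists.
\end{proof}

\begin{lemma}\label{lm:limit}
Every continuous $\le_0$-decreasing sequence $\langle c_i:i<\vartheta\rangle$ of
limit length $\vartheta<\lambda$ has a \emph{limit} $c$, with $c\le_0c_i$ for
all $i$. Its height is the supremum of the heights, and it adds no arrows at
names of the $c_i$. If $\langle\mc F_i:i<\vartheta\rangle$ is increasing and
$\mc F_i$ is $\zeta$-stable in $c_i$, then $\bigcup_i\mc F_i$ is $\zeta$-stable
in $c$.
\end{lemma}

Here \emph{continuous} means that such limits were taken at the earlier limit
stages.

\begin{proof}
Take the direct limit of the iterations, with all their arrows and promises.
Names outside the earlier algebras can occur only if $\vartheta$ has countable
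cofinality. In that case fix $i_k\nearrow\vartheta$, and give each such name its
canonical arrows over every $c_{i_k}$.

After its first appearance, a name $x$ receives arrows only at steps whose
interval of heights meets $\st(\supp x)$. So (C1) follows from (H2). A visible
name of $c$ is already visible in some $c_i$, and this gives (C2) and (C4).

By compactness, (C3) and stability reduce to finding one endomorphism that
satisfies finitely many demands. We may assume that the member of $G$ involved
lies in an earlier algebra. Choose $i$, of the form $i_k$ if possible, so large
that $c_i$ contains this element, the promises involved, and those of the names
that occur before $\vartheta$, and that $\mc F_i$ contains the filter sets
involved. Take $h$ that satisfies the corresponding demands in $c_i$, and also
$h\hat x\in O_\zeta(\hat x)$ for the remaining names $x$. Then $\tilde h$ works.
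\end{proof}

For each $\beta<\lambda$ fix an increasing sequence
$\langle g_{\beta,n}:n<\omega\rangle$ that generates $\D_{\beta+1}$. For
countable $s\subseteq\lambda$, let $\mc G(s)$ consist of the finite unions of
sets $g_{\beta,n}\cap s$ with $\beta\in\st(s)$. By (H2) this family is
countable.

\begin{lemma}\label{lm:trace}
If $v\in\D_\gamma$ and $s_1,\dots,s_k$ are countable, then there is
$u\in\D_\gamma$ such that $v\subseteq u$ and $u\cap s_l\in\mc G(s_l)$ for all
$l$.
\end{lemma}

\begin{proof}
We use induction on $\gamma$; only the case $\gamma=\beta+1$ needs an argument.
Pick $g=g_{\beta,n}\supseteq v$. The union of the sets $g\cap s_l$ with
$\beta\notin\st(s_l)$ belongs to $\D_\beta$. Let $u'$ be given by the inductive
hypothesis for this union, and put $u=g\cup u'$.
\end{proof}

\begin{lemma}\label{lm:reroot}
Let $c'\le_jc$, where $j>0$ and $c$ has height $\gamma$ and algebra $\B$. Then
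there is a condition $c''$, with the same algebra as $c'$, such that
$c''\le_0c$ and $c''\le_jc'$. Moreover, there is an operator
$\rho\in\Sigma_0(c'')$, concentrating on maps into $\B$, such that:
\begin{enumerate}[(a)]
\item each $\gamma$-visible name is fixed by $\rho$-most maps;
\item each visible name of $c''$ is sent to a $\gamma$-visible name by
$\rho$-most maps;
\item $s\rho\in\Lambda_\zeta(c'')$ whenever $\zeta<j$ and
$s\in\Lambda_\zeta(c)$.
\end{enumerate}
\end{lemma}

In (c), $s$ is extended arbitrarily to an ultrafilter of the larger model.

\begin{proof}
Let $\varrho_n:\B'\to\B$ witness that the algebra $\B'$ of $c'$ is
$\sigma$-centered over $\B$. Raise the height $\gamma'$ of $c'$ so that these
maps preserve $\gamma'$-visibility. Below, \emph{new} means new in
$[\gamma,\gamma')$. For a new name $x$, let $R(x)$ be the countable set of all
names
\[
\tr_{u'\setminus u}\varrho_nx,\qquad n<\omega,\quad
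u,u'\in\mc G(\supp\varrho_nx).
\]
Let $c''$ agree with $c'$ at the levels from $j$ on. At each lower level let it
have the arrows and promises of $c$, and also arrows from each new $x$ to the
members of $R(x)$.

Let $b>0$ in $\B'$, and let $F$ be a finite set of names. Choose $n$ and a
$\gamma$-visible $a$ with $0<a\le\varrho_nb$. Write $s_x=\supp\varrho_nx$.
Choose $u'\in\D_{\gamma'}$ that contains $s_x$ for each $\gamma'$-visible
$x\in F$. Then choose $u\in\D_\gamma$ that contains $\supp(a)$, and contains
$u'\cap s_x$ for each $x\in F$ which is not new. By Lemma \ref{lm:trace} we may
assume that $u\cap s_x$ and $u'\cap s_x$ belong to $\mc G(s_x)$ for all
$x\in F$.

Put $h=\tr_{u'\setminus u}\circ\varrho_n$. Then $b\wedge hb\ge b\wedge a>0$. If
$x\in F$ is not new, then $hx=x$. If it is new, then $hx\in R(x)$. If it is
$\gamma'$-visible, then $hx$ is $\gamma$-visible by (C4). By density and
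compactness, some operator $\rho$ has these three properties for every name.
This gives (a) and (b). It also gives (c), because the names in the promises of
$c$ are $\gamma$-visible. In particular, $c''$ satisfies (C3).
\end{proof}

\begin{lemma}\label{lm:copy}
Let $c$ be a condition with algebra $\B$. Let $\R$ be a complete subalgebra of
$\B$ and of a small complete algebra $\C$. Suppose that sets
$O_\zeta(x)\subseteq\C^\omega$ are given for $x\in\C^\omega$, and that
$\iota_\alpha:\C\to\B$, $\alpha<\kappa$, are embeddings over $\R$ such that:
\begin{enumerate}[(i)]
\item $\iota_\alpha[O_\zeta(x)]=O_\zeta(\iota_\alpha x)$;
\item if $a\otimes b>0$, then $a\wedge\iota_\alpha b>0$ for all but finitely
many $\alpha$.
\end{enumerate}
Then there is $c'\le_0c$ whose only nontrivial new step goes from $\B$ to the
completed free product $\B'$, with the $n$-th retraction extending $\iota_n$. It
adds no arrows at old names, and it gives each $x\in\C^\omega$ the prescribed
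sets $O_\zeta(x)$.
\end{lemma}

\begin{proof}
By (ii), retractions that extend $a\otimes b\mapsto a\wedge\iota_nb$ witness
that $\B'$ is $\sigma$-centered over $\B$.

Fix a $\kappa$-complete free ultrafilter on $\kappa$, and let $\B^*$ be the
corresponding ultrapower of $\B$. It is $\sigma$-complete and c.c.c., hence
complete. By (ii), the map $a\otimes b\mapsto[a\wedge\iota_\alpha b]$ identifies
the free product with a subalgebra of $\B^*$. Extend the identity on this
subalgebra to homomorphisms $\varphi:\B'\to\B^*$ and $\psi:\B^*\to\B'$. By
density, $\psi\varphi$ is the identity.

Let $x$ be a name not over $\B$, and let $\varphi x=[x_\alpha]$. Draw an arrow
of level $\zeta$ from $x$ to each $\psi[y_\alpha]\ne x$ with
$y_\alpha\in O_\zeta(x_\alpha)$. By $\kappa$-completeness, only countably many
arrows start at $x$. For $x$ over $\B$ or over $\C$, the names $\psi[y_\alpha]$
are exactly the members of the given set $O_\zeta(x)$, by (i) and
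$\kappa$-completeness. Keep the promises and raise the height.

To verify (C3), take $a\otimes b>0$, finitely many names $x$, and finitely many
promises of level $\zeta$. Include $a$, $b$ and the middle terms of the promises
among the names $x$. For almost all $\alpha$, (C3) for $c$ gives an endomorphism
$h_\alpha$ of $\B$ such that $h_\alpha x_\alpha\in O_\zeta(x_\alpha)$ for these
names and
\[
d_\alpha\wedge a\wedge\iota_\alpha b\wedge h_\alpha(a\wedge\iota_\alpha b)>0,
\]
where $d_\alpha$ is the Boolean value of ``$h_\alpha$ honors the given
promises''. On a measure one set we have $d_\alpha=d$, $h_\alpha a=a'$ and
$h_\alpha\iota_\alpha b=\iota_\alpha b'$ for fixed $d$, $a'$ and $b'$, and
$h_\alpha$ takes fixed values at the middle terms. Let
$h=\psi\circ[h_\alpha]\circ\varphi$. Then $hx\in O_\zeta(x)$ for the given
names. The element $(d\wedge a\wedge a')\otimes(b\wedge b')$ is nonzero, it lies
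below both $a\otimes b$ and $h(a\otimes b)$, and it forces that $h$ honors the
promises.
\end{proof}

\subsection*{The generic iteration}

There is a condition: add $\mu$ Cohen reals, use no arrows or promises, and
raise the height. By Lemmas \ref{lm:reroot} and \ref{lm:limit}, the poset
$\mathbb S$ is $\lambda$-strategically closed, since the second player can keep
her own moves $\le_0$-decreasing and continuous. So $\mathbb S$ adds no
sequences of length less than $\lambda$. Conditions can be coded by subsets of
$\lambda$.

The union $\B_\infty$ of the algebras in the generic filter is a c.c.c.\ algebra
of size $\lambda$, and each name over it is a name of some condition in the
filter. The forcing of Theorem \ref{tm:omega} is $\mathbb S*\B_\infty$. It
preserves the cardinals up to $\lambda$ and forces $\cont=\lambda$.

\begin{lemma}\label{lm:keep}
Suppose that a condition has a promise $(X,A_\xi,\{A_\eta:\eta<\xi\})$ of level
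$\xi$ for all large $\xi<\omega_1$. Then it forces that, in the final model,
every infinite subset of $X$ hits some $A_\xi$.
\end{lemma}

\begin{proof}
Let $y\subseteq X$ hit no $A_\xi$, and regard $y$ as a name of a stronger
condition in the generic filter. For large $\xi$, this condition still has the
promise of level $\xi$, and $y$ is $\xi$-fixed. Some $b\in G$ forces
$y\cap A_\xi\subseteq k$ for some $k$. By (C3) there is $h$ that honors the
promise and satisfies $hb\in G$ and $hy=y$. By \eqref{eq:transfer},
$y\cap hA_\xi\subseteq k$. So $y$ is almost covered by finitely many $A_\eta$,
and hence it is finite.
\end{proof}

\section{Convergent ultrafilters}

Let $\dot{\mc A}$ be forced by $\mathbb S*\B_\infty$ to be a MAD family on
$\omega$ whose members each hit only countably many $T_\xi$. It is enough to
consider such names, since we can mix any given name with one for a MAD family
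that extends $\{T_\xi:\xi<\omega_1\}$. A name $A$ of a condition $c$ is a
\emph{member in $c$} iff $(c,1)\Vdash A\in\dot{\mc A}$.

\begin{definition}
A \emph{position} is a pair $(c,U)$, where $c$ is a condition and $U$ is a name
of a free ultrafilter on its visible sets, such that it is forced that $U$ is
$\zeta$-stable for all $\zeta$ and that
\begin{equation}\tag{$*$}
\text{each member of $U$ hits all but countably many $T_\xi$.}
\end{equation}
We write $(c',U')\le(c,U)$ iff $c'\le_0c$ and $U\subseteq U'$ is forced.

A \emph{response at level $j$} to $(c,U)$ is a condition $c'\le_jc$ together
with $j$-fixed names $z$ and $A$, such that $A$ is a member in $c'$, and $z$ is
forced to be an infinite pseudo-intersection of $U$ with $z\subseteq A$.
\end{definition}

By Lemma \ref{lm:limit}, continuous decreasing sequences of positions of length
less than $\lambda$ have limits.

Property $(*)$ passes from $U$ to $Ut$ provided that, for each name $x$, the
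images $hx$ lie in a fixed countable set for $t$-most $h$. Indeed, if $x\in Ut$
does not hit $T_\xi$, then by \eqref{eq:transfer} one of these countably many
images belongs to $U$ and does not hit $T_\xi$.

\begin{lemma}\label{lm:start}
For each condition $c$ there is a position $(c,U)$.
\end{lemma}

\begin{proof}
For a stem $\sigma$, consider the assignment in $V$ which is principal at
$\sigma(\beta)$ on the domain of $\sigma$ and equals $U^\circ$ elsewhere. It
gives a homomorphism $h_\sigma:\B\to\{0,1\}$. Each name has only countably many
images under these maps, and all of them are ground model sets. Every nonzero
element is sent to $1$ by some $h_\sigma$. So there is an operator $s$ that
concentrates on these maps. Take $e$ from Lemma \ref{lm:dyn} with $j=0$, and put
$U=U^\circ se$.
\end{proof}

\begin{lemma}\label{lm:round}
Let $(c',z,A)$ be a response at level $j>0$ to $(c,U)$. Then there is a position
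$(c'',U'')\le(c,U)$ with $c''\le_jc'$, in which $A$ is visible and $j$-fixed.
Moreover, $U''=Ut$ for an operator $t\in\Sigma_0(c'')$ such that:
\begin{enumerate}[(a)]
\item each visible name of $c''$ is sent to a visible name of $c$ by $t$-most
maps;
\item each $j$-fixed visible name of $c$ is fixed by $t$-most maps.
\end{enumerate}
\end{lemma}

\begin{proof}
Raise the height of $c'$ so that $A$ is visible. Take $c''$ and $\rho$ from the
proof of Lemma \ref{lm:reroot}, and $e\in\Sigma_j(c'')$ from Lemma \ref{lm:dyn}.
Put $t=\rho e$ and $U''=Ut$. Then (a), (b) and $(*)$ hold, and $U''$ is
$\zeta$-stable for $\zeta\ge j$.

Let $x\in U$. For $e$-most $h$, the name $hx$ is visible in $c$, and
$z=hz\subseteq^*hx$ by \eqref{eq:transfer}. Hence $hx\in U\subseteq U\rho$. This
shows that $U\subseteq U''$.

Finally let $\zeta<j$, and pick $s\in\Lambda_\zeta(c)$ with $Us=U$. Then
$s\rho e\in\Lambda_\zeta(c'')\Sigma_{\zeta+1}(c'')\subseteq\Lambda_\zeta(c'')$.
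Since $U''$ and $U$ agree on the visible sets of $c$, we get
$U''(st)=(Us)t=U''$.
\end{proof}

\begin{lemma}\label{lm:response}
For each condition $c$ there are $j>0$ and a position $p$, whose condition
extends $c$, such that every position below $p$ has a response at level $j$.
\end{lemma}

\begin{proof}
Otherwise, starting from Lemma \ref{lm:start}, we can build a continuous
decreasing sequence of positions $\langle p_j:0<j\le\omega_1\rangle$ such that
$p_{j+1}$ has no response at level $j$. Apply Lemma \ref{lm:mathias}, with level
$0$, to the ultrafilter of $p_{\omega_1}$, and let $z$ be the generic set. Since
$\dot{\mc A}$ is forced to be maximal, some further extension $c'$ has a member
$A$ which is forced to hit $z$. For all large $j$, the triple $(c',z\cap A,A)$
is a response at level $j$ to $p_{j+1}$, a contradiction.
\end{proof}

Fix $c$, $j$ and $p$ as in Lemma \ref{lm:response}. Starting from $p$, use Lemma
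\ref{lm:round} repeatedly to build a continuous decreasing sequence
$\langle(c_\beta,U_\beta):\beta<\lambda\rangle$ with strictly increasing
heights. Let $E_\beta$ be the member and $t_\beta$ the operator used at step
$\beta$. The union of the iterations is an iteration of length $\lambda$ in $V$.
Let $\B_\lambda$ be its algebra, and let $U=\bigcup_\beta U_\beta$.

When we refer to the whole sequence, $O_\zeta(x)$ is computed from all its
arrows. By (H2) this set is countable, and if $x$ is visible in $c_\beta$, it is
the same as in $c_\beta$. In particular, each $E_\beta$ is $j$-fixed.

By $(*)$ we have $E_\beta\notin U_{\beta+1}$. Every later $E_{\beta'}$ contains
an infinite pseudo-intersection of $U_{\beta+1}$. Hence
\begin{equation}\label{eq:distinct}
\text{the $E_\beta$ are forced to be pairwise distinct.}
\end{equation}

\begin{lemma}\label{lm:converge}
There are $\B_\lambda$-names $U^\eta$, $\eta<\lambda$, of free ultrafilters with
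$E_\eta\in U^\eta$ and with the following property. If an elementary submodel
$N$ contains the construction above and $\eta\notin N$, then $U^\eta$ and $U$
agree on all names in $N$.
\end{lemma}

\begin{proof}
For $\eta<\beta\le\lambda$ we define an ultrafilter $U^\eta_\beta$ on the sets
that are visible at stage $\beta$. Let $U^\eta_{\eta+1}$ be a free ultrafilter
that extends $U_\eta\cup\{E_\eta\}$. For $\beta>\eta$ let
$U^\eta_{\beta+1}=U^\eta_\beta t_\beta$. At a limit stage take an ultrafilter
that contains every set which belongs to all sufficiently late terms. Put
$U^\eta=U^\eta_\lambda$. By Lemma \ref{lm:round}(b), $E_\eta$ belongs to all
these ultrafilters.

We show by induction that $U^\eta_\beta$ and $U_\beta$ agree on the visible
names in $N$. A name in $N$ that is visible in $c_{\eta+1}$ is visible in
$c_\eta$, as otherwise it would define $\eta$. This settles the first step. At a
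successor step we use that $t_\beta$-most images of a visible name $x\in N$ are
visible in $c_\beta$ and belong to $O_0(x)\subseteq N$. Limit steps are
immediate.
\end{proof}

We refer to the filtration, the sequence of positions, and the sequences of the
$E_\beta$, $t_\beta$ and $U^\eta$, taken together, as the \emph{thread}.

\section{Small traces}

\begin{mlemma}
The condition $c$ has an extension with names $X$ and $A_\xi$, $\xi<\omega_1$,
such that the $A_\xi$ are members which are forced to be distinct and to hit
$X$, and $(X,A_\xi,\{A_\eta:\eta<\xi\})$ is a promise of level $\xi$ for each
$\xi\ge j$.
\end{mlemma}

By Lemma \ref{lm:keep}, this extension forces
$\dot{\mc A}\restriction X=\{A_\xi\cap X:\xi<\omega_1\}$. Since $c$ was
arbitrary, the Main Lemma completes the proof of Theorem \ref{tm:omega}, and
with it the proof of Theorem \ref{tm:main}.

\begin{proof}
Fix cardinals $\mu_n=\mu_n^\omega\ge\kappa$ increasing to $\mu$, and large
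regular cardinals $\chi\ll\chi'$.

\medskip\noindent\textbf{Step 1.} \emph{The ladder.}

For $\nu<\lambda$ choose an increasing sequence of small models
$N^\nu_n\prec H(\chi')$, $n<\omega$, where $N^\nu_n$ is closed under
$\mu_n$-sequences. We require them to contain $\nu$, $H(\chi)$, the thread, and
the sequence of the earlier choices. Their union meets $\lambda$ in an ordinal
$\alpha(\nu)$. The condition $c_{\alpha(\nu)}$ has height $\alpha(\nu)$, and
each member of $\D_{\alpha(\nu)}$ is contained in $N^\nu_n$ for all large $n$.

For club many $\delta$, the condition $c_\delta$ has height $\delta$, and for
all $\nu<\delta$ and $n<\omega$ we have $\alpha(\nu)<\delta$ and
$\{\nu':\alpha(\nu')\in N^\nu_n\}\in\D_\delta$. By (H3), one such $\delta$ has a
ladder $\{\nu_\xi:\xi<\omega_1\}$, listed increasingly. Write
\[
\alpha_\xi=\alpha(\nu_\xi),\quad N_{\xi,n}=N^{\nu_\xi}_n,\quad
A_\xi=E_{\alpha_\xi},\quad W_\xi=U^{\alpha_\xi}.
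\]
The $A_\xi$ are distinct members in $c_\delta$, by \eqref{eq:distinct}. The set
$e_{\xi,n}=\{\eta:\alpha_\eta\in N_{\xi,n}\}$ is a \emph{finite} subset of
$\xi$. By Lemma \ref{lm:converge},
\begin{equation}\label{eq:agree}
\text{$W_\eta$ and $U$ agree on the names in $N_{\xi,n}$ whenever }
\eta\notin e_{\xi,n}.
\end{equation}

\medskip\noindent\textbf{Step 2.} \emph{A tree of copies.}

We choose increasing countably closed models $m_k\prec H(\chi)$ of size $\mu_k$.
They contain the thread and all the $\alpha_\xi$, and every $\delta$-visible
element belongs to one of them. A \emph{letter} of level $\xi$ is a triple
$i=(\xi,k,n)$ with $k\le n<\omega$. Put
\[
r_i=m_k\cap N_{\xi,n},\quad \R_i=\B_\lambda\cap r_i,\quad
\C_i=\B_\lambda\cap m_k,\quad e_i=e_{\xi,n}.
\]
The model $N_{\xi,n}$ contains $r_i$ and the isomorphism type of $m_k$ over
$r_i$. If $Y\subseteq N_{\xi,n}$ has size at most $\mu_k$, then
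$Y\in N_{\xi,n}$ and $m_k\cap Y\subseteq r_i$. So by elementarity we can choose,
one after another, elementary embeddings $\iota_{i,\alpha}:m_k\to H(\chi)$ for
$\alpha<\kappa$ that fix $r_i$ pointwise, and whose ranges lie in $N_{\xi,n}$
and pairwise intersect in $r_i$. We require that $m_{k+1}$ contain all these
ranges, for all $\xi$ and $n$.

A \emph{node} is a finite sequence of letters whose middle coordinates strictly
decrease. List the nonempty nodes in type $\omega_1$, each after its initial
segments. Starting from $c_\delta$, we attach a copy
$\{b^{vi}:b\in\C_i\}$ of $\C_i$ for each node $vi$. We do this by taking the
free product with the current algebra over $\R_i$, where $\R_i$ is identified
with its copy at $v$. The copy at the empty node is $\B_\delta$ itself, with
$b^\emptyset=b$.

Lemma \ref{lm:copy} applies to the embeddings
$b\mapsto(\iota_{i,\alpha}b)^v$ and to the sets $O_\zeta(x)$ of the thread.
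Hypothesis (i) holds by elementarity, since the names in $N_{\xi,n}$ are
$\delta$-visible and the earlier copies carry the copied sets $O_\zeta(x)$. For
(ii), project the given element of the current algebra to the copy at $v$, and
apply Lemma \ref{lm:delta}. At limit stages we use Lemma \ref{lm:limit}.

Let $c^\dagger\le_0c_\delta$ be the resulting condition. All the names
$A^v_\eta$ are $j$-fixed in it. For each node $vi$, where $i$ has level $\xi$,
put
\[
Y_{vi}=A_\xi^{vi}\cup\bigcup_{\eta\in e_i}A^v_\eta .
\]
Let $\mc F$ be the filter generated by these sets and the cofinite sets.

\smallskip\noindent\textbf{Claim 1.} \emph{Each $A_\eta$ hits every member of
$\mc F$.}

Define $\eta(\emptyset)=\eta$. If $i$ has level $\xi$, let $\eta(vi)=\eta(v)$
when $\eta(v)\in e_i$, and let $\eta(vi)=\xi$ otherwise. For every $\eta'$, the
restriction of $W_{\eta'}$ to the names in $r_i$ is an $\R_i$-name. Indeed,
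either $\eta'\in e_i$, and then $W_{\eta'}\in r_i$, or \eqref{eq:agree} applies.
By \eqref{eq:agree}, this restriction is the same for $\eta(v)$ and $\eta(vi)$.

The restrictions of $W_\eta$ to the various $r_i$, together with $A_\eta$,
extend to a free ultrafilter in the extension by $\B_\delta$. We keep extending
it along the construction. When $vi$ is attached, Lemma \ref{lm:union} allows us
to add the copy of $W_{\eta(vi)}$ at $vi$. The final ultrafilter contains
$A^v_{\eta(v)}$ for every node $v$. So it contains $A_\eta$ and every $Y_{vi}$,
which proves Claim 1.

\medskip\noindent\textbf{Step 3.} \emph{Shifting the tree.}

Fix $\xi<\omega_1$. Call a nonempty node \emph{low} iff its first letter has
level less than $\xi$, and \emph{high} otherwise. Let $\beta(v)$ be the step of
the iteration at which the copy at $v$ was attached. For a letter $i=(\xi,k,n)$
and $u\in\D_\delta$, let $h_{i,u}$ be the endomorphism given by the following
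assignment.
\begin{enumerate}[(1)]
\item For $\beta\in(u\cap m_k)\setminus r_i$, the ultrafilter $\mc W_\beta$
extends the copy of $\mc V_\beta$ at the node $i$.
\item For $\beta\in r_i\cap\lambda$, it extends both this copy and the
restriction of $\mc V_\beta$ to the extension by $\B_\delta$. This is possible
by Lemma \ref{lm:union}.
\item If $v$ is high and $iv$ is a node, then
$\mc W_{\beta(v)}=\mc V_{\beta(iv)}$.
\item In all other cases $\mc W_\beta=\mc V_\beta$.
\end{enumerate}
The extensions in (1) and (2) are chosen independently of $u$.

Call a name $x$ \emph{$\xi$-active} iff it is new in $[\alpha_\xi,\delta)$, or
its support contains $\beta(v)$ for a high node $v$. We record two properties of
these maps.

\begin{enumerate}[(A)]
\item \emph{If $x$ is not $\xi$-active, then for all $k$ and $u$ we have
$h_{i,u}x=x$ for all large $n$.}
\end{enumerate}
Indeed, $u\cap\supp(x)\in\D_{\alpha_\xi}$, so this set is contained in
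$N_{\xi,n}$ for large $n$. Then only clauses (2) and (4) concern $\supp(x)$, and
the evaluation agrees with $G$ by induction.

Let $v$ have first letter $(\xi',k',n')$. The retractions at the step $\beta(v)$
send the copy at $v$ into the copy at its predecessor. Hence the support of any
name over the copy at $v$ consists of steps $\beta(v')$, for initial segments
$v'$ of $v$, and of ordinals in $m_{k'+1}\cap N_{\xi',n'}$. In particular, if
$v$ is low, then such a name is not $\xi$-active. The names $A_\eta$ with
$\eta<\xi$ are not $\xi$-active either.

\begin{enumerate}[(A)]\setcounter{enumi}{1}
\item \emph{We have $h_{i,u}a=a^i$ for $a\in\B_\delta\cap m_k$ with
$\supp(a)\subseteq u$. If $v$ is high, with first letter $(\xi',k',n')$, and if
$k>k'$ and $N_{\xi',n'}\cap\lambda\subseteq u$, then $h_{i,u}b^v=b^{iv}$ for all
$b$.}
\end{enumerate}
The first assertion follows from (1) and (2), by induction on the stage at which
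$a$ appears. The second is proved by induction on the length of $v=v'i'$. If
$b\in\R_{i'}$, then $b^v=b^{v'}$. Otherwise the $l$-th retraction of $b^v$ is
$(\iota_{i',l}b)^{v'}$. This is mapped to $(\iota_{i',l}b)^{iv'}$, which is the
$l$-th retraction of $b^{iv}$. Now use (3).

\smallskip\noindent\textbf{Claim 2.} \emph{There is an operator $s_\xi$,
concentrating on the maps $h_{i,u}$, such that each of the following holds for
$s_\xi$-most $h$:}
\begin{enumerate}[(i)]
\item \emph{$hx=x$, for any given $x$ that is not $\xi$-active;}
\item \emph{$hx=h_{i,u}x$ for some $i$ and $u$ with
$u\cap\supp(x)\in\mc G(\supp x)$, for any given $x$;}
\item \emph{$hY_v$ is one of the generators $Y_{v'}$, for any given $v$;}
\item \emph{$hA_\xi=A^i_\xi$ for some letter $i$ of level $\xi$.}
\end{enumerate}

Given finitely many of these demands, choose first a large $k$, then a large $u$
by Lemma \ref{lm:trace}, and then a large $n$. By (A) and (B), the map
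$h=h_{i,u}$ satisfies them. For (iii), note that $hY_v=Y_v$ if $v$ is low and
$hY_v=Y_{iv}$ if $v$ is high. By density and compactness, it remains to see that
we can also arrange $b\wedge hb>0$ for a given $b>0$.

We may assume that $b=a\wedge b_0\wedge b_1$, where $a$ is $\delta$-visible, and
$b_0$ and $b_1$ are finite meets of elements of copies at low and at high nodes,
respectively. The projection of such a meet to $\B_\delta$ is computed by
removing the nodes one at a time, in the reverse order of their attachment. An
element $d^{vi'}$ is thereby replaced with $(\pr_{\R_{i'}}d)^v$. Let $p_0$ and
$p_1$ be the projections of $b_0$ and $b_1$. Then $a\wedge p_0\wedge p_1>0$.

For large $k$, $u$ and $n$ we have $hb=a^i\wedge b_0\wedge b'_1$, where $b'_1$
is obtained from $b_1$ by prefixing $i$ to each node. These nodes do not occur
in $b$. The same computation shows that the projection of $b\wedge hb$ is
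\[
a\wedge p_0\wedge p_1\wedge\pr_{\R_i}(a\wedge p_1)=a\wedge p_0\wedge p_1>0.
\]
This proves Claim 2.

\medskip\noindent\textbf{Step 4.} \emph{The new promises.}

We modify $c^\dagger$. For each $\xi$ and each $\xi$-active name $x$, add arrows
of level $\xi$ from $x$ to the countably many names described in (ii). By (H2),
each name is $\xi$-active for only countably many $\xi$, so (C1) is preserved.
At each level $\zeta$, keep only the promises of $c_{\alpha_\zeta}$. Their names
are not $\xi$-active for $\xi\ge\zeta$, so (C2) is preserved. Adding arrows and
removing promises does not harm (C3). Raise the height so that all the $Y_v$
become visible, and call the resulting condition $c^*$. From now on we regard
$\mc F$ as a filter of visible sets.

For every $\zeta$ we have $c^*\le_\zeta c_{\alpha_\zeta}$. Indeed, the promises
of $c_{\alpha_\zeta}$ of level at least $\zeta$ have been kept, and every name
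that is $\xi$-active for some $\xi\ge\zeta$ is new between $\alpha_\zeta$ and
the height of $c^*$. Hence $c^*\le c$, and each $A_\eta$ is a member in $c^*$.

Let $\xi\ge j$, and take $q_\xi\in\Lambda_\xi(c^\dagger)$. By (i) and (ii), the
operator $q_\xi s_\xi$ belongs to $\Lambda_\xi(c^*)$. Each $A^v_\eta$ is fixed
by $q_\xi$-most maps, so (iii) and (iv) also hold for $q_\xi s_\xi$. In
particular, $\mc F\subseteq\mc Fq_\xi s_\xi$.

Now apply Lemma \ref{lm:mathias} to $c^*$, $\mc F$ and $j$, and let $X$ be the
generic set. By Claim 1 and genericity, $X$ hits every $A_\eta$. For each letter
$i$ of level $\xi$ we have
\[
X\subseteq^*Y_i=A^i_\xi\cup\bigcup_{\eta\in e_i}A_\eta .
\]
So, by (iv) and the last assertion of Lemma \ref{lm:mathias}, for each
$\xi\ge j$ some operator in $\Lambda_\xi$ concentrates on maps that honor
$(X,A_\xi,\{A_\eta:\eta<\xi\})$. The names $X$ and $A_\eta$ for $\eta<\xi$ are
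visible and $\xi$-fixed, and $A_\xi$ is visible and $(\xi+1)$-fixed. Therefore
we still have a condition after adding these promises, and it is as required.
\end{proof}

The family $\{T_\xi:\xi<\omega_1\}$ was used only to obtain
\eqref{eq:distinct}, that is, to keep the members of $\mc A$ out of the
ultrafilter $U$. On a large set, \eqref{eq:refl} supplies such a family for
every $\mc A$. We do not know how to replace it for an arbitrary MAD family on a
set of size at most $\cont$.

\begin{problem}\label{pr:last}
Is it consistent that there is no saturated family on $\aleph_\omega$? Is it
consistent that there is none on $\omega$ \textup{(\cite{ES})}?
\end{problem}

\begin{thebibliography}{99}

\bibitem{BS} A. Blass and S. Shelah, \emph{Ultrafilters with small generating
sets}, Israel J. Math. 65 (1989), 259--271.

\bibitem{BF} J. Brendle and V. Fischer, \emph{Mad families, splitting families
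and large continuum}, J. Symbolic Logic 76 (2011), 198--208.

\bibitem{ES} P. Erd\H os and S. Shelah, \emph{Separability properties of
almost-disjoint families of sets}, Israel J. Math. 12 (1972), 207--214.

\bibitem{FM} M. Foreman and M. Magidor, \emph{A very weak square principle},
J. Symbolic Logic 62 (1997), 175--196.

\bibitem{GJS} M. Goldstern, H. Judah and S. Shelah, \emph{Saturated families},
Proc. Amer. Math. Soc. 111 (1991), 1095--1104.

\bibitem{HJSh} A. Hajnal, I. Juh\'asz and S. Shelah, \emph{Splitting strongly
almost disjoint families}, Trans. Amer. Math. Soc. 295 (1986), 369--387.

\bibitem{HJSo} A. Hajnal, I. Juh\'asz and L. Soukup, \emph{On saturated almost
disjoint families}, Comment. Math. Univ. Carolin. 28 (1987), 629--633.

\bibitem{He} S. H. Hechler, \emph{Classifying almost-disjoint families with
applications to $\beta N-N$}, Israel J. Math. 10 (1971), 413--432.

\bibitem{JL} H. Jakob and M. Levine, \emph{Failure of approachability at the
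successor of the first singular for any cofinality}, arXiv:2503.18898.

\bibitem{JP} H. Jakob and A. Poveda, \emph{On Shelah's approachability ideal},
arXiv:2508.04374.

\bibitem{Ma} M. Magidor, \emph{On the role of supercompact and extendible
cardinals in logic}, Israel J. Math. 10 (1971), 147--157.

\bibitem{MRS} H. Mildenberger, D. Raghavan and J. Stepr\=ans, \emph{Splitting
families and complete separability}, Canad. Math. Bull. 57 (2014), 119--124.

\bibitem{Sh79} S. Shelah, \emph{On successors of singular cardinals}, in: Logic
Colloquium '78, North-Holland, 1979, 357--380.

\bibitem{Sh04} S. Shelah, \emph{Two cardinal invariants of the continuum
$(\mathfrak d<\mathfrak a)$ and FS linearly ordered iterated forcing}, Acta
Math. 192 (2004), 187--223.

\bibitem{Sh11} S. Shelah, \emph{MAD saturated families and SANE player}, Canad.
J. Math. 63 (2011), 1416--1435.

\bibitem{SoSo} D. T. Soukup and L. Soukup, \emph{Infinite combinatorics plain
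and simple}, J. Symbolic Logic 83 (2018), 1247--1281.

\bibitem{SoSz} L. Soukup and Z. Szentmikl\'ossy, \emph{Noetherian properties,
large cardinals, and independence around $\aleph_\omega$}, arXiv preprint, 2025.

\end{thebibliography}

\end{document}
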